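\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Lv}{\mathcal L}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Analytic discs and the boundary growth of the Bergman kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size of the Bergman kernel of a pseudoconvex domain in $\C^n$ under nontangential approach to an arbitrary boundary point of finite type. The kernel is comparable to $\delta^{-2c}|\log\delta|^{-d}$, where the rational number $c$ and the integer $d$ are found by counting the analytic discs that have a given order of contact with the boundary. The Bergman metric obeys a law of the same form. The same count gives the growth exponent of the kernel at every smooth boundary point, including points of infinite type. The proof rests on a resolution theorem for pseudoconvex hypersurfaces.
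\end{abstract}

\section{Introduction}

Let $\Omega\Subset\C^n$, $n\ge2$, be a pseudoconvex domain, and let $\delta(z)$ be the distance from $z$ to $b\Omega$. In terms of the $\bar\partial$-Neumann operator, the Bergman projection is $I-\bar\partial^*N_1\bar\partial$. On the diagonal its kernel is
\[
 K_\Omega(z)=\sup\{|f(z)|^2: f\in\mathcal O(\Omega),\ \|f\|_{L^2}\le1\}.
\]
A basic aim of the $L^2$ theory is to read the behavior of these operators from the geometry of $b\Omega$, in particular from the analytic discs that lie in the boundary or stay close to it.

For $N_1$, discs give a partial answer. Catlin \cite{C83,C87} proved that subellipticity is equivalent to finite type in the sense of D'Angelo \cite{DA82}. On convex domains, compactness is equivalent to the absence of boundary discs \cite{FS98}. On the other hand, Wang, Yuan and Zhang \cite{WYZ26} recently found a smooth pseudoconvex domain in $\C^3$ with compact $N_1$ and a disc in its boundary. Their example suggests that the $L^2$ theory responds to the amount of room around a disc, and not merely to its existence. It is then natural to ask whether counting discs gives exact $L^2$ information.

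The classical test is the growth of $K_\Omega$. It is of order $\delta^{-n-1}$ at strongly pseudoconvex points \cite{H65,F74}, and at least of order $\delta^{-2}$ at all smooth pseudoconvex points \cite{OT87}. Sharp estimates at points of finite type are known in $\C^2$ \cite{C89,NRSW89}, on convex and $\C$-convex domains \cite{M94,NPZ11}, and, for nontangential approach, at semiregular or h-extendible points \cite{DH94,BSY95}. In these cases $1/K_\Omega$ is comparable to the volume of a polydisc.

General points of finite type behave differently. Herbort \cite{He83} showed that the kernel of
\begin{equation}\label{eq:herbort}
 \re z_3+|z_1|^6+|z_1z_2|^2+|z_2|^6<0
\end{equation}
grows like $\delta^{-3}|\log\delta|^{-1}$ at the origin. Diederich and Herbort \cite{DH93} compared the growth exponent with the known geometric invariants. Kamimoto \cite{K04} computed the growth from a Newton polyhedron for model domains with torus symmetry. Chen and Lee \cite{CL09} treated the models $\re z_n+|F(z')|^2<0$, with $F$ holomorphic, by means of the complex singularity exponent of $F$. These two papers are the closest to the present one. To our knowledge, even the existence of a growth exponent was unknown at a general point of finite type.

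We solve the problem for nontangential approach, with no assumption on the form of the boundary. Suppose that $b\Omega$ is $C^\infty$ near $p$, with local defining function $r$. In the $nj$-dimensional space of polynomial maps $\gamma:\C\to\C^n$ of degree less than $j$, consider
\[
 Z_j=\{\gamma:\ \gamma(0)=p,\ r(\gamma(\zeta))=O(|\zeta|^j)\}.
\]
This set is given by real equations, but we shall see that it is a complex algebraic variety. Put
\[
 c(p)=\inf_{j\ge1}\frac{\codim_\C Z_j}{j},\qquad
 d(p)=\limsup_{j\to\infty}\frac{\log(1+n_j)}{\log j},
\]
where $n_j$ is the number of irreducible components of $Z_j$ of codimension exactly $j\,c(p)$.

The proof has two main steps. The first is Theorem~\ref{thm:resolution}: after finitely many blow-ups over a point of finite type, the order of contact of every curve with $b\Omega$ is its intersection number with one fixed divisor. The use of ideals to measure contact is due to D'Angelo \cite{DA82}, whose description involves a family indexed by a unitary group. We show that pseudoconvexity makes finitely many ideals sufficient. The compactness argument is in the manner of Zariski and of Hironaka's \emph{vo\^ute \'etoil\'ee} \cite{Hi73}. The rigidity of leading terms that it uses is related to the study of plurisubharmonic polynomials in two variables in \cite{BS09,FSt10}.

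The second step exploits the fact that, on the resolution, the domain omits a sector around the exceptional set. The idea of using sectors goes back to Bedford and Forn\ae ss \cite{BF78}. Averaging over rotations produces a plurisubharmonic function with self-bounded gradient in McNeal's sense \cite{M02}, and from it a barrier for the pluricomplex Green function. We then localize the kernel as in \cite{Ch99,He99}. The passage from divisors to $Z_j$ follows Musta\c t\u a's description of log canonical thresholds by jets \cite{Mu02,ELM04}. The outcome is the following.

\begin{theorem}\label{thm:main}
Let $\Omega\Subset\C^n$ be pseudoconvex, with boundary of class $C^\infty$ near $p\in b\Omega$. Let $z\to p$ inside a cone $\{z\in\Omega:|z-p|\le a\delta(z)\}$, and write $\delta=\delta(z)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $p$ has finite type $T$, then $c(p)$ is rational, $d(p)\in\{0,\dots,n-1\}$, and
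\[
 K_\Omega(z)\asymp\delta^{-2c(p)}\,|\log\delta|^{-d(p)}.
\]
\item If $p$ has finite type $T$, then for each $v\ne0$ there are $\beta\in\mathbb Q$ and $e\in\mathbb Z$ such that the Bergman metric satisfies $b_\Omega(z;v)^2\asymp\delta^{-2\beta}|\log\delta|^{e}$. The Bergman and Kobayashi metrics are both bounded below by a constant times $\delta^{-1/T}|v|$.
\item Whatever the type of $p$, the sets $Z_j$ are complex algebraic varieties, and
\[
 \lim_{z\to p}\frac{\log K_\Omega(z)}{\log(1/\delta)}=2c(p).
\]
\end{enumerate}
\end{theorem}

At a strongly pseudoconvex point, $c=(n+1)/2$ and $d=0$. For \eqref{eq:herbort} and $j$ divisible by $6$, the set $Z_j$ is described by
\[
 \ord\gamma_3\ge j,\qquad \ord\gamma_1+\ord\gamma_2\ge j/2,\qquad \ord\gamma_1,\ord\gamma_2\ge j/6 .
\]
It has $j/6+1$ components of codimension $3j/2$, which accounts for Herbort's logarithm. On the boundary disc of \cite{WYZ26} the Taylor series of $r$ is Levi-flat, so $K_\Omega=\delta^{-2+o(1)}$ there. The flat terms that produce compactness in that example thus change the kernel by less than any power of $\delta$. Our constants depend on $\Omega$, $p$ and the cone. We make no claim about tangential approach, and we do not obtain a criterion for compactness.

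\section{The construction of the resolution}

Take $p=0$, and write $\Lv u(v)=\sum u_{j\bar k}v_j\bar v_k$. Comparing with the nearest boundary point, and splitting $v$ there into its complex tangential and normal parts, we obtain from pseudoconvexity that
\begin{equation}\label{eq:levi}
 \Lv r(v)\ge-C\bigl(|r|\,|v|^2+|\partial r(v)|\,|v|\bigr)
\end{equation}
in a full neighborhood of $0$. An \emph{arc} is a nonconstant holomorphic germ $\gamma:(\C,0)\to(\C^n,0)$. The type is at most $T$ when
\begin{equation}\label{eq:type}
 \ord(r\circ\gamma)\le T\ord\gamma\qquad\text{for every arc }\gamma .
\end{equation}
Until the proof of Theorem~\ref{thm:main}, $r$ denotes any smooth real germ with $r(0)=0$ that satisfies \eqref{eq:levi} and \eqref{eq:type}. The first two lemmas use only \eqref{eq:levi}.

\begin{lemma}\label{lem:scaling}
Let $g_t$ be holomorphic maps from a complex manifold to $\C^n$ that tend to $0$ locally uniformly, and let $a_t>0$. If $a_t^{-1}r\circ g_t\to P$ locally in $C^2$, then $P$ is plurisubharmonic.
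\end{lemma}

\begin{proof}
Put $u_t=a_t^{-1}r\circ g_t$. By \eqref{eq:levi},
\[
 \Lv u_t(v)\ge-C\bigl(|u_t||dg_t(v)|^2+|\partial u_t(v)||dg_t(v)|\bigr),
\]
and $dg_t\to0$.
\end{proof}

Let $\pi$ be a holomorphic map from a small polydisc, with coordinates $y$ centered at $0$, to $\C^n$. Suppose that for some multi-index $D\ne0$,
\begin{equation}\label{eq:chart}
 \pi^{-1}(0)=\{y^D=0\},\qquad |r\circ\pi|\lesssim|y^D| .
\end{equation}
Taylor's formula with integral remainder, applied to one variable at a time, gives smooth functions $c_{\alpha\beta}$ such that
\begin{equation}\label{eq:expansion}
 r\circ\pi=\sum_{\alpha+\beta=D}c_{\alpha\beta}(y)\,y^\alpha\bar y^\beta .
\end{equation}
For a nonempty set $J\subset\{j:D_j>0\}$, let $P_J$ be obtained from \eqref{eq:expansion} by setting $y_j=0$, $j\in J$, in the coefficients. We call $P=\sum c_{\alpha\beta}(0)y^\alpha\bar y^\beta$ the \emph{leading part} at $0$. Thus $r\circ\pi=P+o(|y^D|)$ as $y\to0$.

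\begin{lemma}\label{lem:rigid}
Assume \eqref{eq:chart}, and write $D=m\epsilon$ with $\epsilon$ a primitive integer vector.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $P_J$ is plurisubharmonic. If $b\in\mathbb R^J$ and $\sum_Jb_jD_j=0$, then $P_J$ is invariant under $y_j\mapsto e^{b_j\tau}y_j$, $j\in J$, for all $\tau\in\C$.
\item $P=q(y^\epsilon)$, where $q$ is a real homogeneous polynomial of degree $m$ on $\C$.
\item If $P\ne0$, then $\ord(r\circ\pi\circ\gamma)=\ord(\gamma^D)$ for every holomorphic curve germ $\gamma$ such that $\gamma^D\not\equiv0$ and $\gamma(0)\in\pi^{-1}(0)$ is close to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Multiply the variables $y_j$, $j\in J$, by $t>0$, and divide \eqref{eq:expansion} by $t^{\sum_JD_j}$. The limit as $t\to0$ is $P_J$. By Lemma~\ref{lem:scaling} it is plurisubharmonic, with the variables $y_j$, $j\in J$, ranging over all of $\C$. Since $P_J$ is homogeneous of degree $D_j$ in each of them, it is bounded on every orbit of the stated action. A bounded subharmonic function of $\tau\in\C$ is constant.

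(b) Apply (a) with $J=\{j:D_j>0\}$ and $\tau$ imaginary. If $c_{\alpha\beta}(0)\ne0$, then $\alpha-\beta$ is parallel to $D$. Since $\alpha+\beta=D$, both $\alpha$ and $\beta$ are integer multiples of $\epsilon$.

(c) For $\gamma(0)=0$ this follows from $r\circ\pi=q(y^\epsilon)+o(|y^D|)$. Let $x\in\{y^D=0\}$ be close to $0$. A coordinate $y_j$ with $D_j>0$ vanishes at $x$, so we can approach $x$ with any prescribed value of $\arg y^\epsilon$. Hence
\[
 \limsup_{y\to x}\frac{|r\circ\pi|}{|y^D|}\ge\frac12\max_{|\zeta|=1}|q(\zeta)|>0 .
\]
The leading part at $x$ is therefore nonzero, and the first case applies in coordinates centered at $x$.
\end{proof}

Let $\mathfrak m$ be the ideal of polynomials vanishing at $0$. For an ideal $\mathfrak a$, write $|\mathfrak a|$ for the sum of the moduli of a set of generators, and $\ord_\gamma\mathfrak a$ for their least order along $\gamma$.

\begin{theorem}\label{thm:resolution}
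There are $\mathfrak m$-primary ideals $\mathfrak a_1,\dots,\mathfrak a_s$, a composition $\pi:X\to\C^n$ of blow-ups with smooth centers over $0$, and positive integers $D_i$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E=\pi^{-1}(0)=\bigcup E_i$ is a divisor with simple normal crossings, and $\mathfrak m\mathcal O_X$ is locally principal.
\item For every arc $\gamma$, with lift $\tilde\gamma$ to $X$,
\begin{equation}\label{eq:contact}
 \ord(r\circ\gamma)=\max_l\ord_\gamma\mathfrak a_l=\sum_iD_i\,(E_i\cdot\tilde\gamma).
\end{equation}
\item If $y^D$ is a local monomial equation of $\sum D_iE_i$, then $|\pi|^T\lesssim|y^D|\lesssim|\pi|$ and $|r\circ\pi|\lesssim|y^D|$. The leading part is nonzero at every point of $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix an integer $N\ge T$, and let $\rho$ be the Taylor polynomial of $r$ of degree $N$. Let $f_1,\dots,f_\ell$ be a basis of the holomorphic polynomials of degree at most $N$ that vanish at $0$, and put $f_0=1$. Write $\rho=\sum c_{ij}f_i\bar f_j$, and set
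\[
 \mathfrak a=(f_if_j:c_{ij}\ne0)+\mathfrak m^{N+1}.
\]
Since $c_{00}=0$, this ideal is $\mathfrak m$-primary. For every choice of basis,
\begin{equation}\label{eq:upper}
 |r|\lesssim|\mathfrak a|,\qquad \ord(r\circ\gamma)\ge\ord_\gamma\mathfrak a .
\end{equation}
We show that finitely many bases suffice to attain equality for all arcs.

A \emph{model} is a projective birational morphism $\pi_Y:Y\to\C^n$ with $Y$ smooth. By Hironaka's theorem \cite{Hi64}, the models form a directed system, and any finite set of nonzero ideals becomes locally monomial and principal on some model. Let $\mathcal E$ be the inverse limit of the fibers $\pi_Y^{-1}(0)$, each with its Euclidean topology. It is compact, and it maps onto each fiber.

Fix $\xi=(x_Y)\in\mathcal E$. We choose the basis by elimination. Starting from any basis, pass to a model on which one of its elements divides all the others at $x_Y$, and call that element $f_1$. Subtract constant multiples of $f_1$ from the others, so that their quotients by $f_1$ vanish at $x_Y$. Repeat with the remaining elements. In the end, every quotient $f_j/f_i$ with $0\le i<j$ is holomorphic and zero at $x_Y$. Let $\mathfrak a$ be the ideal of this basis. On a further model there are coordinates $y$ centered at $x_Y$ in which
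\[
 f_i\circ\pi_Y=u_i\,y^{\alpha_i},\quad u_i(0)\ne0,\qquad \mathfrak a\mathcal O_Y=(y^D).
\]
The multi-indices $\alpha_i$ are distinct, and \eqref{eq:chart} holds.

Take an arc $\gamma$ that is the image of a curve through $x_Y$. By \eqref{eq:type} and \eqref{eq:upper}, $\ord_\gamma\mathfrak a<(N+1)\ord\gamma$. Thus for each $g\in\mathfrak m^{N+1}$, the holomorphic function $(g\circ\pi_Y)/y^D$ vanishes at $x_Y$. It follows that $(r-\rho)\circ\pi_Y=o(|y^D|)$, and that $\alpha_i+\alpha_j=D$ for some pair with $c_{ij}\ne0$. The leading part at $x_Y$ is therefore
\[
 \sum_{\alpha_i+\alpha_j=D}c_{ij}\,u_i(0)\overline{u_j(0)}\;y^{\alpha_i}\bar y^{\alpha_j}.
\]
It is nonzero, because the monomials are distinct. By Lemma~\ref{lem:rigid}(c), $\ord(r\circ\gamma)=\ord_\gamma\mathfrak a$ for every arc with a lift to $Y$ centered in a certain neighborhood of $x_Y$.

These neighborhoods define an open cover of $\mathcal E$. Choose a finite subcover, with ideals $\mathfrak a_1,\dots,\mathfrak a_s$, and a model that dominates the finitely many models involved. Every arc lifts to it after a substitution $\zeta\mapsto\zeta^k$, which multiplies all orders by $k$. This proves the first equality in \eqref{eq:contact}.

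Now let $\pi:X\to\C^n$ be a log resolution of $\mathfrak m$ and of all the ideals $\mathfrak a_l$ and $\mathfrak a_l+\mathfrak a_{l'}$. They are $\mathfrak m$-primary, so the centers can be taken over $0$. At each point of $E$ the generators of the $\mathfrak a_l\mathcal O_X$ are totally ordered by divisibility, since their pairwise sums are principal. Put $D_i=\max_l\ord_{E_i}\mathfrak a_l$. Then $y^D$ is locally a generator of the smallest of these ideals. This gives the second equality in \eqref{eq:contact}, and $|r\circ\pi|\lesssim|y^D|\lesssim|\pi|$.

A vanishing leading part would contradict \eqref{eq:contact}. Finally, \eqref{eq:type} applied to a curve transverse to $E_i$ at a general point gives $D_i\le T\ord_{E_i}\mathfrak m$. Hence $|\pi|^T\lesssim|y^D|$.
\end{proof}

\section{Growth of the Bergman kernel}

\subsection{Estimates near the exceptional set}

We identify $X\setminus E$ with $\C^n\setminus\{0\}$. Let $\sigma_i$ be the length of the canonical section of $\mathcal O(E_i)$ in a smooth metric, and put $\lambda_0=\prod\sigma_i^{D_i}$. Our aim is to correct $\log\lambda_0$ by bounded terms so as to obtain plurisubharmonic barriers. The corrections will be fixed functionals of the trigonometric polynomial that describes $r$ on a small circle around $E$.

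Put $M=\prod D_i$ and $L=2\pi M$. Let $\mathcal T$ be the space of real trigonometric polynomials $f(\theta)=\sum_{|j|\le M}a_je^{ij\theta/M}$, with the norm of $L^2(0,L)$. Let $\mathcal K$ be the cone of nonzero $f\in\mathcal T$ with $\int_0^Lf\ge0$. By compactness, there is $\eta_0>0$ such that every $f\in\mathcal K$ satisfies
\begin{equation}\label{eq:sector}
 f\ge2\eta_0\|f\|\quad\text{on some interval of length }\eta_0 .
\end{equation}
Define
\[
 \Phi(f)=\frac14\log\int_0^Lf_+^4\,d\theta,\qquad
 \Psi(f)=\int_0^L\frac{\theta(\theta-L)}{2L}\Bigl(\frac{f(\theta)}{\|f\|}-\eta_0\Bigr)_+^4d\theta .
\]
Both functionals are $C^3$ near $\mathcal K$. For $t>0$ we have $\Phi(tf)=\Phi(f)+\log t$ and $\Psi(tf)=\Psi(f)$.

\begin{lemma}\label{lem:average}
There are $\varepsilon,\varepsilon'>0$ with the following property. Let $W$ be a complex manifold and $f:W\to\mathcal T\setminus\{0\}$ a smooth map such that $e^{\re\tau}f(y)(\im\tau)$ is plurisubharmonic on $W\times\C$. Then $f$ takes values in $\mathcal K$, and $\Phi\circ f$ is plurisubharmonic. Moreover, $\varphi=(\Phi+\varepsilon\Psi)\circ f$ satisfies
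\[
 \Lv\varphi(v)\ge\varepsilon'|\partial\varphi(v)|^2
\]
at all points where $f(y)(0)\le\eta_0\|f(y)\|$.
\end{lemma}

\begin{proof}
Subharmonicity in $\tau$ says that $f+f''\ge0$, so $f\in\mathcal K$. Define $F:W\times\C\to\mathcal K$ by
\[
 F(y,\tau)(\theta)=e^{\re\tau}f(y)(\theta+\im\tau).
\]
For each $\theta$, the function $F(\cdot)(\theta)$ is plurisubharmonic. We prove the assertions for $F$ and then restrict to $\tau=0$. Put
\[
 \Lambda=\Phi\circ F=\re\tau+\Phi\circ f,\qquad \psi=\Psi\circ F .
\]
The function $e^{4\Lambda}=\int F_+^4$ is plurisubharmonic. It remains so when any local holomorphic function of $y$ is substituted for $\tau$. Hence $\Lambda$ is plurisubharmonic.

Consider the semipositive Hermitian form $H(v)=\Lv\Lambda(v)+4|\partial\Lambda(v)|^2$. Differentiating under the integral gives
\[
 e^{4\Lambda}H(v)=\int_0^L\bigl(3F_+^2|\partial F(v)|^2+F_+^3\,\Lv F(v)\bigr)\,d\theta .
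\]
Here $\partial F(v)\in\mathcal T\otimes\C$, and $\Lv F(v)$ is a nonnegative element of $\mathcal T$. The norm of a trigonometric polynomial of bounded degree is controlled by its $L^1$ norm on any interval of length $\eta_0$. So \eqref{eq:sector} yields
\[
 \frac{\|\partial F(v)\|^2}{\|F\|^2}+\frac{\|\Lv F(v)\|}{\|F\|}\lesssim H(v).
\]
By the chain rule and the homogeneity of $\Psi$,
\begin{equation}\label{eq:psi}
 |\partial\psi(v)|^2+|\Lv\psi(v)|\lesssim H(v).
\end{equation}

Now take a point with $F(0)\le\eta_0\|F\|$, and let $g=(F/\|F\|-\eta_0)_+^4$, so that $g(0)=0$. The function $\psi$ does not depend on $\re\tau$, and $\im\tau$ acts on $g$ by translation. Two integrations by parts and \eqref{eq:sector} give
\[
 4\Lv\psi(\partial_\tau)=\int_0^L\frac{\theta(\theta-L)}{2L}g''\,d\theta
 =\frac1L\int_0^Lg\,d\theta-g(0)\ge\frac{\eta_0^5}{L}.
\]
Write $v=v'+s\partial_\tau$ with $s=2\partial\Lambda(v)$. Then
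\[
 H(v')=\Lv\Lambda(v),\qquad H(\partial_\tau)=1,\qquad H(v)=\Lv\Lambda(v)+|s|^2 .
\]
Expanding $\Lv\psi(v)$ and estimating the terms that contain $v'$ by \eqref{eq:psi}, we get
\[
 \Lv\psi(v)\ge\frac{\eta_0^5}{8L}|s|^2-C\Lv\Lambda(v).
\]
For $\varepsilon=1/(2C)$ it follows that
\[
 \Lv(\Lambda+\varepsilon\psi)(v)\gtrsim H(v)\gtrsim|\partial(\Lambda+\varepsilon\psi)(v)|^2 .
\]
All constants depend only on $M$.
\end{proof}

\begin{proposition}\label{prop:weights}
There are $R,\eta,\beta>0$ and $C^2$ functions $\Lambda,\varphi$ on $\{w\in\C^n:0<|w|<R\}$, both equal to $\log\lambda_0+O(1)$, such that $\Lambda$ is plurisubharmonic and $-e^{-\beta\varphi}$ is plurisubharmonic on $\{r<\eta e^\Lambda\}$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:average} in charts, show that the results nearly agree on overlaps, and absorb the errors. We shrink the neighborhood of $E$ whenever necessary.

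Cover $E$ by finitely many small coordinate polydiscs $V$ in which $E$ is a union of coordinate hyperplanes, with coordinates defined near $\overline V$. Denote by $y_i$ the coordinate that defines $E_i$. The \emph{logarithmic fields} are the $y_i\,\partial/\partial y_i$, the derivatives in the remaining coordinates, and their conjugates. Write $g=O_*(h)$ if $g$ and its derivatives of order at most two along these fields are $O(h)$. This notion is independent of the chart.

Put $\varrho=|\pi|$. Fix a Hermitian metric $\omega$ on $X$, and let $\omega_*=\omega+\sum|\partial\log\sigma_i|^2$. If $g=O_*(h)$, then $|\Lv g|\lesssim h\,\omega_*$ and $|\partial g|^2\lesssim h^2\omega_*$.

\emph{Local functions.} By Theorem~\ref{thm:resolution}(a), $\varrho$ is a product of powers of the $\sigma_i$ and a positive smooth function. Fix $\kappa>0$ so small that $\min_i\sigma_i=o(\varrho^\kappa)$ near $E$. For a pair $a=(V,i)$ let
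\[
 W_a=\{y\in V\setminus E:\sigma_i<\varrho^\kappa\}.
\]
These sets cover a punctured neighborhood of $E$. Cutoffs in the charts and in the quotients $\sigma_i/\varrho^\kappa$ give a subordinate partition of unity with $\chi_a=O_*(1)$.

Let $R^a_\theta$ multiply $y_i$ by $\exp(\sqrt{-1}\,\theta/D_i)$ and fix the other coordinates. Define $f_a:W_a\to\mathcal T$ by
\[
 f_a(y)(\theta)=P_{\{i\}}(R^a_\theta y).
\]
Then $e^{\re\tau}f_a(y)(\im\tau)$ is $P_{\{i\}}$ with $y_i$ replaced by $e^{\tau/D_i}y_i$. It is plurisubharmonic by Lemma~\ref{lem:rigid}(a). From \eqref{eq:expansion},
\begin{equation}\label{eq:fa}
 f_a=O_*(\lambda_0),\qquad f_a(y)(\theta)=r(\pi(R^a_\theta y))+O_*(\sigma_i\lambda_0).
\end{equation}
Near a point of $E_i$, the leading part $q(y^\epsilon)$ is nonzero, and $R^a_\theta$ sweeps out all values of $\arg y^\epsilon$. Hence $\|f_a\|\asymp\lambda_0$ on $W_a$ near $E$, and Lemma~\ref{lem:average} applies to $f_a$.

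\emph{Overlaps.} We claim that
\begin{equation}\label{eq:overlap}
 f_a-f_b=O_*(\varrho^\kappa\lambda_0)\qquad\text{on }W_a\cap W_b .
\end{equation}
Let $a=(V,i)$ and $b=(V',j)$. By compactness it suffices to argue near a point $x\in E$ in the closure of the overlap. Such a point lies in $E_i\cap E_j$.

Suppose first that $i=j$. The map $(R^a_\theta)^{-1}R^b_\theta$ preserves each component of $E$ through $x$, and it is the identity on $E_i$ and on its normal bundle. So it multiplies each coordinate that defines such a component by a factor $1+y_ig$, and adds a term $y_ig$ to each other coordinate. Here the functions $g$ are holomorphic and uniformly bounded. By \eqref{eq:expansion}, this map changes $r\circ\pi\circ R^a_\theta$ by $O_*(\sigma_i\lambda_0)$. Now \eqref{eq:fa} gives \eqref{eq:overlap}.

Suppose next that $V=V'$ and $i\ne j$. Up to $O_*((\sigma_i+\sigma_j)\lambda_0)$, the functions $f_a$ and $f_b$ are $P_{\{i,j\}}\circ R^a_\theta$ and $P_{\{i,j\}}\circ R^b_\theta$. These are equal by Lemma~\ref{lem:rigid}(a). The general case follows by combining the two cases.

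Set
\[
 \Lambda_0=\sum_a\chi_a\,\Phi\circ f_a,\qquad
 \varphi_0=\sum_a\chi_a\,(\Phi+\varepsilon\Psi)\circ f_a .
\]
Both functions equal $\log\lambda_0+O(1)$. By \eqref{eq:overlap}, and since $\Phi$ and $\Psi$ are $C^3$ and homogeneous, they differ on $W_a$ from $\Phi\circ f_a$ and $(\Phi+\varepsilon\Psi)\circ f_a$ by $O_*(\varrho^\kappa)$. If $\eta_1>0$ is small, then $r<\eta_1\lambda_0$ implies $f_a(y)(0)\le\eta_0\|f_a(y)\|$, by \eqref{eq:fa}. Lemma~\ref{lem:average} therefore gives
\begin{equation}\label{eq:almost}
 \Lv\Lambda_0\ge-C\varrho^\kappa\omega_*,\qquad
 \Lv\varphi_0\ge\frac{\varepsilon'}2|\partial\varphi_0|^2-C\varrho^\kappa\omega_*,
\end{equation}
the second inequality holding on $\{r<\eta_1\lambda_0\}$.

\emph{Absorbing the errors.} Since $\pi$ is a composition of blow-ups, $-\sum h_iE_i$ is relatively ample for suitable positive integers $h_i$. Thus there is a function $\psi_0$, equal to $\sum h_i\log\sigma_i$ plus a smooth function, with $\Lv\psi_0\gtrsim\omega$ near $E$. The same inequality holds for $\psi_i=\psi_0+\varepsilon_1\log\sigma_i$ if $\varepsilon_1>0$ is small. All these functions tend to $-\infty$ at $E$ and are bounded below by $C\log\varrho$.

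For small $s>0$, the function $h=\sum_{i\ge0}e^{s\psi_i}$ tends to $0$ at $E$ and satisfies
\[
 \Lv h=\sum_{i\ge0}e^{s\psi_i}\bigl(s\Lv\psi_i+s^2|\partial\psi_i|^2\bigr)\gtrsim\varrho^{\kappa/2}\omega_*,
 \qquad |\partial h|^2\le h\,\Lv h .
\]
Put $\Lambda=\Lambda_0+h$ and $\varphi=\varphi_0+h$. By \eqref{eq:almost}, near $E$ the function $\Lambda$ is plurisubharmonic, and $\Lv\varphi\ge\beta|\partial\varphi|^2$ on $\{r<\eta_1\lambda_0\}$ for some $\beta>0$. The last inequality says that $-e^{-\beta\varphi}$ is plurisubharmonic.
\end{proof}

\subsection{Localization}

Put $\lambda=e^\Lambda$ and $\lambda(0)=0$. By Theorem~\ref{thm:resolution}(c),
\begin{equation}\label{eq:lambda}
 |r|\lesssim\lambda,\qquad |w|^T\lesssim\lambda(w)\lesssim|w| .
\end{equation}
For small $t>0$ let
\[
 U_t=\{|w|<R:r(w)<t\},\qquad S_t=\{|w|<R:\lambda(w)<t\}.
\]

\begin{proposition}\label{prop:green}
There is a constant $C_0$ such that, for every small $t$, some continuous plurisubharmonic function $u_t:U_t\to[-\infty,0)$ satisfies
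\[
 \{u_t<-C_0\}=U_t\cap S_{t/\eta},
\]
and differs from $\Lambda$ by a constant on this set.
\end{proposition}

\begin{proof}
Put $x=\Lambda-\log(t/\eta)$ and $g=-(t/\eta)^\beta e^{-\beta\varphi}$. On $U_t\cap\{x\ge0\}$ we have $r<\eta\lambda$, so $g$ is plurisubharmonic near this set. Also $-g\asymp e^{-\beta x}$, uniformly in $t$. Hence there are $a_0,x_1>0$, independent of $t$, such that $g\le-a_0$ where $x=0$, and $g\ge-a_0/4$ where $x\ge x_1$. With $B=8x_1/a_0$, define
\[
 u_t=\begin{cases}
 x-4x_1,&x\le0,\\
 \max\{x-4x_1,\,Bg\},&0\le x\le x_1,\\
 Bg,&x\ge x_1 .
 \end{cases}
\]
In the maximum, the first term is strictly larger at $x=0$, and the second is strictly larger at $x=x_1$. So $u_t$ is plurisubharmonic. It is negative, and we can take $C_0=4x_1$.
\end{proof}

For an open set $W\ni0$ and a $k$-jet $\mathbf j$ at $0$, let $I_W(\mathbf j)$ be the infimum of $\int_W|F|^2$ over the holomorphic functions $F$ on $W$ with that jet. This quantity increases with $W$. The next lemma is a standard consequence of H\"ormander's estimate; compare \cite{Ch99,He99}.

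\begin{lemma}\label{lem:extension}
Let $W\ni0$ be a bounded pseudoconvex open set, and let $s\ge0$. Let $u:W\to[-\infty,0)$ be continuous and plurisubharmonic, of class $C^2$ on $\{u<-s\}\setminus\{0\}$, with $u\le\log|w|+O(1)$. Then
\[
 I_W(\mathbf j)\le C_{n,k}\,e^{(2n+2k+1)s}\,I_{\{u<-s\}}(\mathbf j).
\]
\end{lemma}

\begin{proof}
Let $f$ be holomorphic on $\{u<-s\}$ with jet $\mathbf j$. Take a smooth $\chi$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. The weight $\phi=2(n+k)u+e^u$ is plurisubharmonic, and $\Lv\phi\ge e^u|\partial u|^2$ on the support of $\chi'(u+s)$. H\"ormander's estimate \cite{H65}, in the form for semipositive weights given in \cite{B05}, provides a solution of $\bar\partial g=f\,\bar\partial\chi(u+s)$ with
\[
 \int_W|g|^2e^{-\phi}\le\int_W|f|^2\chi'(u+s)^2e^{-u-\phi}
 \le Ce^{(2n+2k+1)s}\int_{\{u<-s\}}|f|^2 .
\]
Near $0$ the function $g$ is holomorphic and $|g|^2|w|^{-2n-2k}$ is integrable, so its $k$-jet vanishes. Since $\phi\le1$, the function $F=\chi(u+s)f-g$ has the required bound.
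\end{proof}

\subsection{The growth estimates}

Put $A_i=1+\ord_{E_i}\det d\pi$ and $c_r=\min_iA_i/D_i$. Let $d_r+1$ be the largest number of components $E_i$ with $A_i=c_rD_i$ that have a common point. By a \emph{size} we mean a function $t^{2\xi}|\log t|^m$ with $\xi\in M^{-1}\mathbb Z_{>0}$ and $m\in\{0,\dots,n-1\}$. Sizes are totally ordered by their decay as $t\to0$, and only finitely many exceed a given one.

\begin{lemma}\label{lem:model}
We have $\vol S_t\asymp t^{2c_r}|\log t|^{d_r}$. For each $k$ there are a basis $\mathbf j_l$ of the space of $k$-jets and sizes $s_l$ such that
\[
 I_{S_t}\Bigl(\sum_l a_l\mathbf j_l\Bigr)\asymp\sum_l|a_l|^2s_l(t),
\]
uniformly in the coefficients and in small $t$. For $k=0$ the single size is comparable to $\vol S_t$.
\end{lemma}

\begin{proof}
Use the finitely many polydiscs $V$ covering $E$. In each of them, $\lambda\asymp|y^D|$ and $|\det d\pi|\asymp\prod|y_i|^{A_i-1}$. Integration in polar coordinates gives
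\[
 v_\alpha(t):=\int_{V\cap\{|y^D|<t\}}|y^\alpha|^2\prod_i|y_i|^{2A_i-2}
 \asymp t^{2\xi}|\log t|^{m}.
\]
Here $\xi$ is the minimum of $(\alpha_i+A_i)/D_i$ over the components of $E$ in $V$, and $m+1$ is the number of indices that attain it. The case $\alpha=0$ gives the volume.

For a holomorphic function $F$ on $S_t$, let $F_\alpha$ be the Taylor coefficients of $F\circ\pi$ in one of the charts. The sets $V\cap\{|y^D|<t/C\}$ are complete Reinhardt domains, so the monomials are orthogonal on them. Since $\pi$ is injective off $E$,
\begin{equation}\label{eq:coeff}
 |F_\alpha|^2v_\alpha(t)\le C_\alpha\int_{S_t}|F|^2 .
\end{equation}
For a fixed germ $g\ne0$, the function $|g\circ\pi|$ is bounded near $E$ by a constant times a finite sum of $|y^\alpha|$ with $g_\alpha\ne0$. Hence $\int_{S_t}|g|^2$ is comparable to a size $s(g)$, namely the largest $v_\alpha$ with $g_\alpha\ne0$ in some chart.

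The germs of at most a given size form an ideal of finite codimension. For small enough sizes this ideal lies in $\mathfrak m^{k+1}$, because its elements vanish to high order on every $E_i$. The images of these ideals form a flag in the space of $k$-jets. Choose a basis $\mathbf j_l$ compatible with the flag, and for each $l$ a representative $g_l$ of the least possible size $s_l$. The function $\sum a_lg_l$ gives the upper bound.

The coordinate $a_l$, viewed as a functional on germs, vanishes on the ideal of germs of size strictly less than $s_l$. This ideal has finite codimension, and it is the common kernel of the functionals $g\mapsto g_\alpha$ with $v_\alpha\gtrsim s_l$. So $a_l$ is a finite linear combination of these functionals, and \eqref{eq:coeff} gives the lower bound. For $k=0$ the representative is a unit, whose size is that of $\vol S_t$.
\end{proof}

\begin{lemma}\label{lem:count}
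The sets $Z_j$ defined by $r$ are complex algebraic. The numbers $c$ and $d$ that they define are $c_r$ and $d_r$.
\end{lemma}

\begin{proof}
By \eqref{eq:contact}, $Z_j$ is the finite union of the algebraic sets $\{\ord_\gamma\mathfrak a_l\ge j\}$. All orders in \eqref{eq:contact} are determined by a finite jet, so that identity also holds for formal arcs.

We use the change of variables theorem for arcs; see \cite[Lemma 3.4]{DL99} and \cite[Section 2]{ELM04}. Let $\nu\ne0$ be a multi-index, and fix a connected component of $\bigcap_{\nu_i>0}E_i$. Consider the formal arcs whose lifts are centered on that component and satisfy $E_i\cdot\tilde\gamma=\nu_i$ for all $i$. The theorem says that they form an irreducible constructible set, defined by conditions on a finite jet, of codimension $\sum\nu_iA_i$.

These sets are disjoint. Apart from the constant map, the preimage of $Z_j$ in the space of formal arcs is the union of those with $\sum\nu_iD_i\ge j$. All but finitely many of them lie in $\{\ord\gamma\ge j'\}$, for any given $j'$. Therefore
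\[
 \codim Z_j=\min\Bigl\{\sum\nu_iA_i:\ \sum\nu_iD_i\ge j,\ \bigcap_{\nu_i>0}E_i\ne\emptyset\Bigr\}\ge c_rj,
\]
with equality when $M$ divides $j$. This proves $c=c_r$.

The components of codimension $c_rj$ correspond to the sets above for which $\sum\nu_iD_i=j$ and $\nu$ is supported in $\{i:A_i=c_rD_i\}$. Their number is $O(j^{d_r})$, and it is comparable to $j^{d_r}$ when $j$ is a large multiple of $M$. Hence $d=d_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r$ again be a defining function of $\Omega$, and put $W=\Omega-z$. In the cone, $|z|\asymp-r(z)\asymp\delta$. Moreover,
\begin{equation}\label{eq:translate}
 r(z+w)=r(z)+r(w)+O(\delta|w|).
\end{equation}

Suppose first that $p$ has finite type. From \eqref{eq:lambda} and \eqref{eq:translate},
\[
 S_{\delta/C}\subset W,\qquad W'=W\cap\{|w|<R\}\subset U_{C\delta}.
\]
Apply Lemma~\ref{lem:extension} to $W$ with $u=\log(|w|/\operatorname{diam}\Omega)$, and then to $W'$ with the function $u_{C\delta}$ of Proposition~\ref{prop:green}. In both cases $s$ is independent of $z$. With a larger $C$, we obtain
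\begin{equation}\label{eq:sandwich}
 I_{S_{\delta/C}}(\mathbf j)\le I_W(\mathbf j)\lesssim I_{S_{C\delta}}(\mathbf j)
\end{equation}
for all $k$-jets $\mathbf j$. For $k=0$ we have $K_\Omega(z)=1/I_W(1)$. So (i) follows from Lemmas~\ref{lem:model} and~\ref{lem:count}.

For (ii), recall that
\[
 \frac1{K_\Omega(z)\,b_\Omega(z;v)^2}=\inf_{\mathbf j\in\mathcal A}I_W(\mathbf j),
\]
where $\mathcal A$ is the affine space of $1$-jets with value $0$ and with derivative $1$ in the direction $v$. Order the basis of Lemma~\ref{lem:model} by decreasing size. Let $l$ be the first index for which $\mathcal A$ does not meet $\{a_1=\dots=a_l=0\}$. Then $|a_1|+\dots+|a_l|$ is bounded away from zero on $\mathcal A$, while some jet in $\mathcal A$ has $a_1=\dots=a_{l-1}=0$. By \eqref{eq:sandwich}, the infimum is comparable to $s_l(\delta)$. This gives the stated form of $b_\Omega$.

By \eqref{eq:lambda}, $|w|\lesssim\delta^{1/T}$ on $S_{C\delta}$. Testing with the function $\langle w,v\rangle/|v|^2$ in \eqref{eq:sandwich} gives $b_\Omega(z;v)\gtrsim\delta^{-1/T}|v|$.

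For the Kobayashi metric, let $\gamma$ be a holomorphic map from the unit disc to $W$ with $\gamma(0)=0$. Since $\Omega$ is bounded, $\gamma$ maps a disc of fixed radius $r_0$ into $W'$. There $u_{C\delta}(\gamma(\zeta))\le\log(|\zeta|/r_0)$, by the maximum principle. So $|\gamma|\lesssim\delta^{1/T}$ on the disc of radius $r_0e^{-C_0}$, and Cauchy's estimate gives $|\gamma'(0)|\lesssim\delta^{1/T}$. This proves (ii).

Finally, let $p$ be arbitrary, and put $r_N=r+|w|^{2N}$. This germ satisfies \eqref{eq:levi} near $0$, because the Levi form of $|w|^{2N}$ absorbs errors of order $|w|^{2N-1}|v|^2$. For an arc $\gamma$, the first nonzero homogeneous term of $r\circ\gamma$, if there is one, is subharmonic by Lemma~\ref{lem:scaling}. It cannot cancel a positive multiple of a power of $|\zeta|$. Hence
\[
 \ord(r_N\circ\gamma)=\min\{\ord(r\circ\gamma),\,2N\ord\gamma\}.
\]
Thus $r_N$ satisfies \eqref{eq:type}, and
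\[
 Z_j(r_N)=Z_j(r)\cap\{\ord\gamma\ge j/(2N)\}.
\]
Taking $2N\ge j$, we see from Lemma~\ref{lem:count} that $Z_j(r)$ is complex algebraic. Its irreducible components are invariant under $\gamma(\zeta)\mapsto\gamma(t\zeta)$, so each contains the constant map. Passing to $Z_j(r_N)$ imposes at most $nj/(2N)$ further linear equations. It follows that
\begin{equation}\label{eq:cN}
 c(p)\le c_{r_N}\le c(p)+\frac n{2N}.
\end{equation}

Form $S_t$ and $U_t$ from $r_N$. By \eqref{eq:translate}, for small $\delta$ we have $S_{\delta/C}\subset W$ and $W\cap\{|w|<\delta^{1/(2N)}\}\subset U_{C\delta}$. The proof of \eqref{eq:sandwich} applies again, except that the first use of Lemma~\ref{lem:extension} now costs a factor $\delta^{-(2n+1)/(2N)}$. With constants depending on $N$,
\[
 \frac{\delta^{(2n+1)/(2N)}}{\vol S_{C\delta}}\lesssim K_\Omega(z)\lesssim\frac1{\vol S_{\delta/C}}.
\]
By Lemma~\ref{lem:model}, every limit point of $\log K_\Omega(z)/\log(1/\delta)$ lies between $2c_{r_N}-(2n+1)/(2N)$ and $2c_{r_N}$. Letting $N\to\infty$ and using \eqref{eq:cN} proves (iii).
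\end{proof}

\end{document}
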